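\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsfonts}
\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{hyp}[equation]{Hypothesis}
\theoremstyle{definition}
\newtheorem{rmk}[equation]{Remark}
\numberwithin{equation}{section}

\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\QQ}{{\mathbb Q}}
\newcommand{\CC}{{\mathbb C}}
\newcommand{\WW}{{\mathbb W}}
\newcommand{\ad}{{\mathbf A}}
\newcommand{\fp}{{\mathfrak p}}
\newcommand{\fw}{{\mathfrak w}}
\newcommand{\fa}{{\mathfrak a}}
\newcommand{\fL}{{\mathfrak L}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cR}{{\mathcal R}}
\newcommand{\cV}{{\mathcal V}}
\newcommand{\cY}{{\mathcal Y}}
\newcommand{\sT}{{\mathsf T}}
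\newcommand{\half}{{\tfrac12}}
\DeclareMathOperator{\Eis}{Eis}
\DeclareMathOperator{\Pol}{Pol}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\sg}{sg}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\Sym}{Sym}

\begin{document}

\title[Non-vanishing of almost all central values]
{Non-vanishing of almost all central $L$-values for unitary groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $H$ be a definite unitary group in $n$ variables over a totally real field. Let $\pi$ run through the automorphic representations of $H$ of fixed weight and growing $\fp$-power level, where $\fp$ is a split prime of degree one. We show that $L(\frac12,\pi\times\chi)\neq0$ for $100\%$ of the $\pi$ with even functional equation, provided that at one real place the exponents of $\pi\times\chi$ all have the same sign. For tempered $\pi$ the exceptions are bounded with a power saving, and the same is true at fixed level and growing weight. The rank, the CM field and the tame level are arbitrary. The proof treats the theta correspondence as a matrix over the Iwasawa algebra of $GL(n,\ZZ_p)$. As a consequence we obtain non-zero Gross-Prasad periods for almost all members of these families that have the right signs.
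\end{abstract}

\maketitle

\section*{Introduction}

Piatetski-Shapiro asked how the arithmetic classes can be recognized in the non-holomorphic coherent cohomology of a Shimura variety. For unitary groups, Harris proposed in \cite{H14} to integrate a class against automorphic forms on a smaller unitary group. Such a test is only useful when the integral does not vanish identically, and the heart of \cite{H14} is an argument that produces \emph{some} representation of the smaller group with a non-zero period. By the Gan-Gross-Prasad conjecture, now a theorem \cite{Z,BCZ}, this is a statement about one central value in a family of $L$-functions. The argument cannot say how many members of the family would do. One expects that nearly all of them do: outside a set of density zero, a central value should vanish only when the sign of the functional equation requires it. This is the even half of the conjecture of Brumer \cite{Br} and Katz-Sarnak \cite{KS}.

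Results of this strength have been confined to low rank. They are known for the twists of a fixed form on $GL(1)$ or $GL(2)$ by characters, as in the work of Rohrlich \cite{Ro} and Vatsal \cite{V}. When the form on $GL(2)$ varies, the method of moments gives a proportion of at most one half \cite{IS,BF}, but Xue \cite{X} has recently reached proportion one in level one, using modular forms modulo $2$. For $GL(3)$ there are mollified moments (see \cite{WW} and the references there), and there are quantitative results for $U(3)\times U(2)$ \cite{MRY}. We know of no earlier density one theorem for a family of automorphic representations of $GL(n)$ or $U(n)$ with $n>2$, other than families of twists.

This paper proves such a theorem for every $n$. Let $H$ be a definite unitary group in $n$ variables for a CM extension $E/F$, and let $\chi$ be a Hecke character of $E$ of the parity that makes $L(s,\pi\times\chi)$ conjugate symplectic. Fix a weight, a tame level, and a prime $\fp$ of $F$ that splits in $E$ and has $F_\fp=\QQ_p$. The space of forms of principal level $\fp^k$ has dimension $N_k\asymp p^{kn^2}$. Theorem \ref{mainthm} asserts that the $\pi$ whose $L$-function has a zero of positive even order at the center account for only $o(N_k)$ of these dimensions, and that the tempered ones among them account for
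$$O\bigl(N_k^{\,1-1/n^2}\bigr).$$
Theorem \ref{weightthm} gives the same saving at fixed level and growing weight. Since the exceptional sets have density zero, finitely many $\chi$ can be treated at once. This gives non-zero Gross-Prasad periods against endoscopic representations of $U(n+1)$, for almost all $\pi$ with the right signs (Corollary \ref{GP}).

These statements need one qualification. We assume that there is a real place at which the exponents of $\pi\times\chi$ all have the same sign (Hypothesis \ref{onesign}). There is no condition at the other real places, and no ordinarity condition at $\fp$. We prove nothing about the derivative when the sign is odd, and we obtain no lower bound for the non-zero values.

The proof has a $p$-adic half and an analytic half. Hypothesis \ref{onesign} makes the theta correspondence between $H$ and the unitary groups of the same size into a matrix of bounded measures on an open subgroup of $GL(n,\ZZ_p)$. The integrality of theta functions behind this is in the spirit of \cite{Fi,BK}, and is related to the $p$-adic $L$-functions of \cite{EW,EHLS}. That such objects should exist on a whole deformation space is predicted by Loeffler \cite{Lo}. An old theorem of Harris on Iwasawa modules \cite{H79}, first applied to automorphic multiplicities by Calegari and Emerton \cite{CE}, then shows that the set of $\pi$ with vanishing theta lift has a density, with bounded denominator. We deduce that this set is essentially invariant under anticyclotomic twists. Thus a positive density of vanishing central values would yield a positive density of $\pi$ \emph{all} of whose twists have vanishing central value. The analytic half rules this out. After averaging over the twists, the second moment reduces to a count of lattice points.

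We begin with statements about measures, which involve no $L$-functions, and specialize as we go. Sections 2 and 3 apply them to theta series, \S4 counts signs, and \S5 contains the analytic estimate and the main theorem. The last section treats growing weights and periods.

\section{Kernels of convolution by $p$-adic measures}

Let $p$ be a prime and $K_k=1+p^kM_n(\ZZ_p)$. Fix $k_0\ge2$ and put $K=K_{k_0}$. Let $\breve\QQ_p$ be the completion of the maximal unramified extension of $\QQ_p$. We fix an isomorphism of $\CC$ with an algebraic closure of $\breve\QQ_p$. The letter $\cO$ denotes the ring of integers of a finite extension of $\breve\QQ_p$, to be enlarged when necessary, and $\varpi$ is a uniformizer.

A \emph{measure} on $K$ is a finitely additive function on compact open sets with values in $p^{-c}\cO$, for some $c$ and $\cO$. The measures form the ring $\Lambda=\bigcup_\cO\cO[[K]][1/p]$. The group $K$ is uniform of dimension $n^2$. Hence $\cO[[K]]$ and $\Omega=\overline{\mathbb F}_p[[K]]$ are noetherian local domains, and the graded ring of $\Omega$ for its maximal ideal $\mathfrak m$ is a polynomial ring in $n^2$ variables $x_i$ \cite[Ch.~7]{DDMS}.

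\begin{lem}\label{noeth}
The domain $\Lambda$ is left and right noetherian.
\end{lem}

\begin{proof}
A finitely generated one-sided ideal $I$ is generated by $I_\cO=I\cap\cO[[K]]$ for large $\cO$. The image $\bar I$ of $I_\cO$ in $\Omega$ does not depend on $\cO$. If $I\subset I'$ and $\bar I=\bar I'$, then $I'_\cO=I_\cO+\varpi I'_\cO$, so $I=I'$ by Nakayama's lemma. The ascending chain condition is thus inherited from $\Omega$.
\end{proof}

A row $\mu=(\mu_1,\dots,\mu_r)\in\Lambda^r$ acts on $r$-tuples of locally constant or polynomial functions on $K$ by
\begin{equation}\label{action}
(\mu\phi)(u')=\sum_i\int_K\phi_i(uu')\,d\mu_i(u).
\end{equation}
For $\cM\subset\Lambda^r$ let $\cM^\perp$ be the common kernel of the rows in $\cM$. By Lemma \ref{noeth} it is already the common kernel of finitely many of them. Let $\Pol_D$ be the space of polynomials of degree at most $D$ in the matrix entries. The first formula below is essentially the theorem of \cite{H79}. For much sharper results on single weights of $SL(2)$, see \cite{Fu}.

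\begin{prop}\label{corank}
For every $\cM\subset\Lambda^r$ there is an integer $c(\cM)$, with $0\le c(\cM)\le r$, such that
\begin{align*}
\dim\bigl(\cM^\perp\cap C(K/K_k)^r\bigr)&=c(\cM)\,[K:K_k]+O(p^{k(n^2-1)}),\\
\dim\bigl(\cM^\perp\cap\Pol_D^r\bigr)&=c(\cM)\dim\Pol_D+O(D^{n^2-1}).
\end{align*}
\end{prop}

\begin{proof}
Let $\cV$ be $C(K/K_k)$ or $\Pol_D$, and let $\bar\cV$ be the reduction of the lattice of $\cO$-valued functions in $\cV$. In the first case $\bar\cV$ is dual to $\Omega/J$, where the graded ideal of $J$ contains all the $x_i^{p^{k-k_0}}$.

In the second case $\bar\cV$ is dual to $\Omega/J$ with $J=\mathfrak m^{D+1}$. To see this, use the coordinate $x=(u-1)/p^{k_0}$. Left translation by an element of $K$ sends $x$ to $x+y$ with $y=a+p^{k_0}ax$. For an integer-valued polynomial $Q$ we have $Q(x+y)-Q(x)=\sum_{b\ne0}\binom yb\Delta^bQ(x)$, where the $\Delta^b$ are the iterated difference operators. By Lucas' congruence, $\binom yb$ is congruent modulo $p$ to an integer-valued polynomial in $x$ of degree at most $|b|/p$. So $\mathfrak m$ lowers degrees, $\mathfrak m^{D+1}$ kills $\bar\cV$, and the dimensions agree.

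Now let $a\in\Lambda$ be non-zero, and scale it to have non-zero reduction $\bar a\in\Omega$. The kernel of $a$ on $\cV$ is no larger than the kernel of $\bar a$ on $\bar\cV$, which is dual to $\Omega/(J+\bar a\Omega)$. The dimension of this quotient is at most the number of monomials that lie outside the graded ideal of $J$ and are not divisible by the leading monomial of $\bar a$. That number is within the stated error term.

Finally, we may take $\cM$ to be a finite matrix. As $\Lambda$ has a skew field of fractions, this matrix can be made diagonal by elementary operations and by multiplying rows and columns by non-zero elements. By what we have just shown, each step changes the dimension of the kernel by at most the error term. Take $c(\cM)$ to be $r$ minus the number of non-zero diagonal entries.
\end{proof}

Suppose now that $C^\infty(K)^r=\bigoplus_{\pi\in\cF}\cA_\pi$, with each $\cA_\pi$ stable under right translation. For $Z\subset\cF$ put $\cA_Z=\bigoplus_{\pi\in Z}\cA_\pi$, and let
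$$|Z|_k=\dim\cA_Z^{K_k},\qquad N_k=|\cF|_k.$$
We call $Z$ \emph{negligible} if $|Z|_k=O(p^{-k}N_k)$. We call it \emph{closed} if $\cA_Z=\cM^\perp$ for some $\cM$, and \emph{constructible} if it lies in the Boolean algebra generated by the closed sets. Any intersection of closed sets is closed, and equals a finite subintersection. Proposition \ref{corank} and inclusion-exclusion give the following.

\begin{cor}\label{density}
A constructible set $Z$ has a density $d(Z)\in\frac1r\ZZ$, and $|Z|_k=d(Z)N_k+O(p^{-k}N_k)$. In particular, $Z$ is negligible as soon as $|Z|_k=o(N_k)$.
\end{cor}

Let $\Gamma\cong\ZZ_p$ and let $\hat\Gamma$ be its group of characters of finite order. Suppose given a continuous homomorphism $\delta:K\to\Gamma$ and elements $\delta_i\in\Gamma$. Assume that for each $\nu\in\hat\Gamma$ the operator $(\nu\phi)_i(u)=\nu(\delta_i+\delta(u))\phi_i(u)$ permutes the $\cA_\pi$, and write $\nu\cA_\pi=\cA_{\pi\otimes\nu}$.

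\begin{cor}\label{twist}
Let $Z$ be closed, and let $Z_\infty$ be the set of $\pi$ such that $\pi\otimes\nu\in Z$ for all $\nu\in\hat\Gamma$. Then $Z\setminus Z_\infty$ is negligible.
\end{cor}

\begin{proof}
The product of a measure and a locally constant function is a measure, so twisting preserves closed sets. It also preserves densities. By Corollary \ref{density}, the Boolean algebra of constructible sets modulo negligible sets has at most $r$ atoms. The divisible group $\hat\Gamma$ therefore acts trivially on it. Hence each twist of $Z$ differs from $Z$ by a negligible set, and $Z_\infty$ is the intersection of finitely many twists.
\end{proof}

\section{Central values and theta series}

\subsection*{Preliminary notation}

Let $F$ be totally real of degree $d$, with adele ring $\ad$ and additive character $\psi$. Let $E$ be a totally imaginary quadratic extension of $F$, with quadratic character $\eta$. Let $W$ be a totally definite hermitian space of dimension $n\ge1$ over $E$. Put $H=U(W)$ and $[H]=H(F)\backslash H(\ad)$. Let $\chi$ be a unitary Hecke character of $E$ whose restriction to $\ad^\times$ is $\eta^n$.

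Let $\fp=\fw\bar\fw$ be a prime of $F$ that splits in $E$, with $F_\fp=\QQ_p$, and identify $H_\fp=GL(W_\fw)=GL(n,\QQ_p)$. Fix a compact open subgroup $U=\prod U_v$ of $H(\ad_f^\fp)$ and an irreducible representation $\tau$ of $H_\infty$. Let $S$ be a finite set of places, containing $\fp$ and the places above $2$ and $\infty$, outside which $E$, $W$, $\chi$, $\psi$ are unramified and $U_v$ is hyperspecial. Let $S_0$ be the set of finite places in $S$ that do not split in $E$. Haar measures give volume $1$ to $H_\infty$ and to each $U_v$, and we put $v_k=\vol K_k$. We take $k_0\ge2$ so large that $\chi_\fw$ is trivial on $\det K$.

Let $\cF$ be the set of automorphic representations $\pi$ of $H$ with $\pi_\infty=\tau$ and $\pi^U\ne0$. Let $\cA$ be the space of smooth $U$-invariant functions on $[H]$ of type $\tau$, and $\cA_\pi$ its $\pi$-isotypic part. By weak approximation, $H(\ad)=\coprod_iH(F)x_iH_\infty UK$ with $x_i\in H(\ad_f^\fp)$. The group $H_\infty UK$ acts freely on $[H]$, because $K$ is torsion free. Choose an orthonormal basis $(\phi_l)$ of the $\tau$-isotypic functions on $H_\infty$, and write
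$$\phi(x_ih_\infty u)=\sum_l\phi_l(h_\infty)\phi_{il}(u).$$
This identifies $\cA$ with $C^\infty(K)^r$, as in \S1. If $m(\pi)$ is the automorphic multiplicity, then
$$|Z|_k=\sum_{\pi\in Z}m(\pi)\dim\tau\,\dim\pi_f^{UK_k},\qquad N_k=v_k^{-1}(\dim\tau)^2\vol[H].$$

Divide $U(1)(F)\backslash U(1)(\ad)$ by the maximal compact subgroups of the $U(1)(F_v)$ for $v\neq\fp$, and then by torsion. The result is a group $\Gamma\cong\ZZ_p$, and the determinant gives $\delta:H(\ad)\to\Gamma$. The twists $\pi\otimes\nu=\pi\otimes(\nu\circ\delta)$ are of the kind considered in \S1. They do not change $\pi_v$ at non-split places. We put $\Gamma_k=\delta(K_k)$.

At a real place $v$, identify $E_v$ with $\CC$. Write $\chi_v(z)=(z/\bar z)^{m/2}$, and let $(a_1>\dots>a_n)$ be the Harish-Chandra parameter of $\tau_v$. The \emph{exponents} of $\tau\times\chi$ at $v$ are the numbers $a_i+m/2\in\half+\ZZ$. The following is assumed from now on.

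\begin{hyp}\label{onesign}
There is a real place $v_0$ at which the exponents of $\tau\times\chi$ all have the same sign.
\end{hyp}

\subsection{The doubling method}

We recall what we need from \cite{Li,HKS,LR} and \cite[\S\S5--7]{GQT}. Let $G=U(W\oplus-W)\supset H\times H$. Let $P$ be the stabilizer of the diagonal, $\det$ the determinant of $P$ on the diagonal, and $I(s)$ the representation unitarily induced from $\chi|\cdot|_E^s\circ\det$. A section $f$ is viewed as a function on $H$ by $f(h)=f(h,1)$. Since $H_v$ is open and dense in $P_v\backslash G_v$, each $I_v(s)$ contains $C_c^\infty(H_v)$, and the invariant norm on $I_v(0)$ is that of $L^2(H_v)$.

The Eisenstein series $\Eis(f_s)$ is holomorphic at $s=0$, and its value there depends only on $f_0$. Let $\sT(f_s)$ be the operator on $L^2([H])$ with kernel
$$\kappa(y,x)=\chi(\det y)^{-1}\Eis(f_s)(x,y).$$
As $P(F)\backslash G(F)=H(F)$, this is the continuation of the convolution operator $\rho(f_s)=\int f_s(h)\rho(h)\,dh$, where $\rho$ is the right regular representation. We also write $\pi_v(f_{v,s})$ for the meromorphic continuation of the local integral. For unramified data, the spherical section acts on the spherical vector by
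\begin{equation}\label{unram}
\pi_v(f_{v,s}^\circ)=\frac{L_v(s+\half,\pi\times\chi)}{b_v(s)},\qquad b_v(s)=\prod_{i=0}^{n-1}L_v(2s+n-i,\eta^i\chi|_{F_v^\times}).
\end{equation}
Here $L(s,\pi\times\chi)$ is the standard $L$-function, of degree $n$ over $E$. This formula holds for any unramified $\chi_v$. For our $\chi$, the product $b^S(0)$ is finite and non-zero.

Let $V$ be an $n$-dimensional skew-hermitian space and $H'=U(V)$. Let $\omega$ be the Weil representation of $H\times H'$ defined by $\psi$ and $\chi$, with theta functional $\theta$. Two vectors $\varphi,\varphi'$ define a section $f_{\varphi,\varphi'}\in I(0)$, whose restriction to $H$ is $\langle\omega(h)\varphi,\varphi'\rangle$. Locally, these sections span a subrepresentation $\cR(V_v)$. A collection $(V_v)$ is \emph{coherent} if it comes from a global space. The following facts are known.
\begin{itemize}
\item[(D1)] $I_v(0)$ is the orthogonal sum of the $\cR(V_v)$, which are irreducible and inequivalent.
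\item[(D2)] The global intertwining operator $M(s)$ is holomorphic at $0$. It acts there on $\bigotimes\cR(V_v)$ by $+1$ if $(V_v)$ is coherent, and by $-1$ otherwise. In the latter case $\Eis$ vanishes on $\bigotimes\cR(V_v)$.
\item[(D3)] (Siegel-Weil \cite{I}.) Let $V$ be anisotropic, and let $f(g)=\omega^\square(g)\Phi(0)$, where $\omega^\square$ is the Weil representation of $G\times H'$ on $\mathcal S(V(\ad)^n)$. Then, for the probability measure on $[H']$,
$$\Eis(f)(g)=2\int_{[H']}\sum_{x\in V^n}\omega^\square(g,h')\Phi(x)\,dh'.$$
\item[(D4)] If $\pi_v$ is tempered, the integral $\pi_v(f_{v,s})$ converges absolutely near $s=0$ \cite[Lemma 9.5]{GI}.
\end{itemize}
Put $\Theta_\varphi\phi(h')=\int_{[H]}\theta(\omega(x,h')\varphi)\phi(x)\,dx$. Then (D3) gives
\begin{equation}\label{rallis}
\sT(f_{\varphi,\varphi'})=2\,\Theta_{\varphi'}^*\Theta_\varphi.
\end{equation}

At a real place $I_v(0)=C^\infty(H_v)$ is multiplicity free under $H_v\times H_v$. So there is exactly one $V_v$ for which $\tau_v^\vee$ occurs in $\omega_v$. We write $V_\infty$ for the collection of these spaces. For the two definite spaces, the Fock model is $\det^{(m\pm n)/2}\otimes\Sym\bigl((\mathrm{std}^{\pm1})^{\oplus n}\bigr)$. Thus Hypothesis \ref{onesign} says precisely that \emph{$V_{v_0}$ is definite}. From now on $V$ denotes a global space of type $V_\infty$, unramified outside $S$. All such $V$ are anisotropic.

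\subsection{The vanishing set}

Let $Z\subset\cF$ be the set of $\pi$ such that
$$L^S(s+\half,\pi\times\chi)\,\pi_{S_0}(f_s)$$
vanishes at $s=0$ for every holomorphic section $f_s$ of $I_{S_0}(s)$ that is bi-invariant under $U_{S_0}$. The expression is always holomorphic at $0$, because the Eisenstein series is. Taking $f_s=1_{U_{S_0}}$ gives the first part of the next lemma.

\begin{lem}\label{ZL}
If $\pi\in Z$ then $L^S(\half,\pi\times\chi)=0$. The converse holds if $\pi_{S_0}$ is tempered. It also holds if $L^S(\half,(\pi\otimes\nu)\times\chi)\neq0$ for some $\nu\in\hat\Gamma$.
\end{lem}

\begin{proof}
In both cases $\pi_{S_0}(f_s)$ is holomorphic at $0$. In the first this is (D4). In the second, divide the holomorphic expression attached to $\pi\otimes\nu$ by its $L$-function.
\end{proof}

At a split place $v=w\bar w$ we realize $\omega_v$ on functions on $W_w\otimes V_w=M_n(F_v)$. The group $H_v$ acts by $\chi_w(\det h)|\det h|^{-n/2}\varphi(h^{-1}x)$, and $H'_v$ acts similarly on the right. The matrix coefficient of $\chi_w(\det x)1_{U_v}(x)$ is then a positive multiple of $1_{U_v}$. A \emph{test vector} is a translate under $H'(\ad_f^\fp)$ of a tensor $\varphi^\fp=\bigotimes_{v\ne\fp}\varphi_v$, where $\varphi_v$ is
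\begin{itemize}
\item any Fock vector at the real places;
\item any $U_v$-fixed vector for $v\in S_0$;
\item the vector just described at the split places of $S$;
\item the unramified vector outside $S$.
\end{itemize}
For any $\varphi^\fp$ define a distribution on $M_n(\ZZ_p)$ by
$$\mu[\varphi^\fp](B)=\theta(\varphi^\fp\otimes1_B).$$

\begin{prop}\label{thetaker}
The space $\cA_Z$ is the common kernel, for the action \eqref{action}, of the rows
$$\bigl(\mu[\omega(x_i)\omega(\phi_l)\varphi^\fp]\big|_K\bigr)_{i,l},$$
as $V$ and the test vector $\varphi^\fp$ vary.
\end{prop}

\begin{proof}
Let $\phi\in\cA^{K_k}$. Consider the sections $f\in I(0)$ that are $H_\infty\times H_\infty$-finite at infinity, bi-invariant under $U_{S_0}$ at $S_0$, equal to $1_{K_k}$ at $\fp$ and to $1_{U_v}$ at the other split places of $S$, and spherical outside $S$. On $\cA_\pi^{K_k}$ the operator $\sT(f)$ is a non-zero multiple of the value at $0$ of $\tau(f_\infty)\otimes L^S(s+\half,\pi\times\chi)\pi_{S_0}(f_s)$. The common kernel of these operators is stable under $H_\infty$ and under the Hecke algebra at $S_0$, which act irreducibly on $\tau\otimes\pi_{S_0}^{U_{S_0}}$. So this kernel is all of $\cA_\pi^{K_k}$ if $\pi\in Z$, and is zero otherwise.

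By (D1), (D2) and \eqref{rallis}, it follows that $\phi\in\cA_Z$ if and only if $\Theta_\varphi\phi=0$ for all $\varphi=\varphi^\fp\otimes1_{K_k}$. Now $H'(\ad)=H'(F)H'(\ad^\fp)K$, and Fock vectors are dense in the Schwartz space. It is therefore equivalent to ask that $\Theta_\varphi\phi(u')=0$ for all such $\varphi$ and all $u'\in K$. Since $\omega(u,u')1_{K_k}=1_{uK_ku'^{-1}}$, we have
$$\Theta_\varphi\phi(u')=v_k\sum_{i,l}\int_K\phi_{il}(uu')\,d\mu[\omega(x_i)\omega(\phi_l)\varphi^\fp](u).\qedhere$$
\end{proof}

\section{Theta functions as $p$-adic measures}

Let $\WW=W\otimes_EV$, viewed as a symplectic space over $F$. An orthogonal basis of $V$ determines a complex structure on $\WW_\infty$ that commutes with $E$ and $H_\infty$ and is positive for $\psi$. We use the corresponding Fock space $\Sym(\WW_\infty)\varphi_0$, where $\varphi_0$ is the vacuum.

Since $V_{v_0}$ is definite, $E$ acts on the complex vector space $\WW_{v_0}$ through a single embedding $\sigma_0$. So $\bar\sigma_0$ does not occur in $\WW_\infty$. The embedding $\sigma_0$ depends only on $V_{v_0}$. \emph{We choose the isomorphism of \S1 so that $\sigma_0$ induces the prime $\bar\fw$.} Then $\bar\sigma_0$ is the only embedding that induces $\fw$.

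We have $\WW_\fp=X\oplus Y$, with $X=\WW_\fw=M_n(\QQ_p)$ and $Y=\WW_{\bar\fw}$. In the model $\mathcal S(X)$ used above, the elements of $X$ in the Heisenberg group act by translations and those of $Y$ act by multiplication by characters. Put $X_0=M_n(\ZZ_p)$.

We recall the classical dictionary \cite{Mu}. Let $\fL\subset\WW$ be an $\cO_E$-lattice, so small that its closure $\hat\fL$ in $\WW(\ad_f)$ is a subgroup of the Heisenberg group. The symplectic form defines a line bundle $\cL$ on the abelian variety $A=\WW_\infty/\fL$. If $\varphi_f$ is fixed by $\hat\fL$, then
\begin{equation}\label{reduced}
\vartheta(\varphi_f;z)=\sum_{j\ge0}\frac1{j!}\,\theta(z^j\varphi_0\otimes\varphi_f),\qquad z\in\WW_\infty,
\end{equation}
is the reduced theta function of a section $s(\varphi_f)$ of $\cL$. This is compatible with passing to sublattices. An element of the finite adelic Heisenberg group that commutes with $\hat\fL$ acts on the sections through the theta group of $\cL$, above the corresponding torsion point.

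\begin{prop}\label{bounded}
If $\varphi_\infty$ is a Fock vector and $\varphi_f^\fp$ is arbitrary, then $\mu[\varphi_\infty\otimes\varphi_f^\fp]$ is a measure.
\end{prop}

\begin{proof}
Choose $\fL$ so that $\hat\fL$ fixes $\varphi_f=\varphi_f^\fp\otimes1_{X_0}$. The variety $A$ is isogenous to a product of CM abelian varieties. For suitable $\cO$ it therefore extends to an abelian scheme over $\cO$, together with the action of $\cO_E$ and the bundle $\cL$. After scaling, $s(\varphi_f)$ extends as well.

Let $\alpha\in\cO_E$ generate a positive power of $\fw$. Its eigenvalues on the Lie algebra of $A$ are $p$-adic units, because $\bar\sigma_0$ does not occur. So $\alpha$ is \'etale over $\cO$. The dual of $\bar\alpha$ is conjugate to $\alpha$ under the polarization, so it is \'etale too. Hence the groups $A[\bar\alpha^j]$ are of multiplicative type, and they are diagonalizable since $\cO$ is strictly henselian.

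Given $k$, choose $j$ with $\alpha^j\fL_\fw\subset p^kX_0$, and let $A'=\WW_\infty/\alpha^j\fL$. The map $A'\to A$ is isomorphic to $\alpha^j$, so it is an \'etale isogeny over $\cO$. Let $\cL'$ be the pullback of $\cL$. Let $Y_k\subset Y$ be the lattice dual to $p^kX_0$. It commutes with $\alpha^j\hat\fL$. The closure $\cY_k$ of $Y_k/\fL_{\bar\fw}$ in $A'$ is a diagonalizable group scheme.

By flatness, the theta group of $\cL'$ restricts to a commutative extension of $\cY_k$ by $\mathbb G_m$ over $\cO$. Its splittings form a torsor under the Cartier dual of $\cY_k$, which is \'etale and so constant. Thus every splitting on the generic fibre extends over $\cO$. In particular, the Heisenberg action of $Y_k$ comes from an action of $\cY_k$ on the $\cO$-module $H^0(A',\cL')$.

A representation of a diagonalizable group scheme is the direct sum of its weight spaces. The weight components of $s(\varphi_f)$ are the sections $s(\varphi_f^\fp\otimes1_{x+p^kX_0})$, for $x\in X_0/p^kX_0$. These sections are therefore integral.

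Since $A'\to A$ is \'etale, their jets of any fixed order at the origin lie in the lattice of integral jets of $\cL$, which does not depend on $k$. By \eqref{reduced}, $\theta(\varphi_\infty\otimes\cdot)$ is a fixed linear form on the jets of a fixed order. Its values on that lattice lie in $p^{-c}\cO'$ for some $c$ and $\cO'$.
\end{proof}

Combining this with Proposition \ref{thetaker}, we obtain:

\begin{cor}\label{closed}
The set $Z$ is closed.
\end{cor}

\section{The sign of the functional equation}

Let $\cF^+$ be the set of $\pi\in\cF$ for which $L^S(s,\pi\times\chi)$ has even order at $s=\half$. Let $w$ be the involution of $I_{S_0}(0)$ that acts on $\cR(V_{S_0})$ by $+1$ if $V_{S_0}$, $V_\infty$ and the unramified spaces form a coherent collection, and by $-1$ otherwise. Put
$$e^+=\half(1+w)1_{U_{S_0}},\qquad\beta=\|e^+\|^2=e^+(1).$$
The last equality holds because $e^+$ is an orthogonal projection of $1_{U_{S_0}}$. If $S_0$ is not empty, both signs occur, and $\beta>0$ once $U_{S_0}$ is small enough.

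\begin{lem}\label{sign}
There is a function $\sg(\sigma)=\pm1$ on the irreducible representations of $H_{S_0}$, depending on $\tau$ only through $V_\infty$, with the following properties.
\begin{itemize}
\item[(a)] It is a constructible function of the cuspidal support of $\sigma$.
\item[(b)] If $\sigma$ is tempered, then $\sigma(wf)=\sg(\sigma)\sigma(f)$ for $f\in I_{S_0}(0)$.
\item[(c)] A representation $\pi\in\cF$ lies in $\cF^+$ if and only if $\sg(\pi_{S_0})=1$.
\end{itemize}
\end{lem}

\begin{proof}
Define $M_S(s)$ by
$$M(s)(f_S\otimes f_s^\circ)=\frac{b^S(-s)}{b^S(s)}\,M_S(s)f_S\otimes f_{-s}^\circ.$$
It is a scalar multiple of the product of the local intertwining operators. The local functional equation \cite{LR} reads $\pi_S(M_S(s)f_s)=\gamma_S(s,\pi_S)\pi_S(f_s)$, where
$$\gamma_S(s,\pi_S)=c(s)\prod_{v\in S}\pi_v(-1)\,\gamma(s+\half,\pi_v\times\chi_v)$$
and $c(s)$ is independent of $\pi_S$. The factors in the product are regular and non-zero at $s=0$, since $\gamma(\half+s)\gamma(\half-s)$ is constant. The same is true of $c(s)$, by (D2) and (D4).

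For a representation $\sigma$ of a general linear group, with $\gamma$ the Godement-Jacquet factor, we have
\begin{equation}\label{GJ}
\bigl[\gamma(s,\sigma)\gamma(s,\sigma^\vee)\bigr]_{s=1/2}=\sigma(-1)\,(-1)^{\mathrm{ord}_{1/2}\gamma(s,\sigma)}.
\end{equation}
The order is zero when $\sigma$ is unitary. So at a split place the factor $\pi_v(-1)\gamma(\half,\pi_v\times\chi_v)$ is the same for all unitary $\pi_v$. At a real place it is the scalar by which the normalized intertwining operator acts on $\cR(V_v)$. Hence, for $\pi_\infty$ of type $V_\infty$ and $\pi_S$ unitary at the split places, $\gamma_S(0,\pi_S)$ is a function $\sg(\pi_{S_0})$ of $\pi_{S_0}$ alone. Now (b) follows from (D2) and (D4).

Let $v\in S_0$, and let $\sigma_1\otimes\dots\otimes\sigma_t\otimes\pi_0$ be the cuspidal support of $\pi_v$. By the multiplicativity of $\gamma$-factors \cite{LR} and \eqref{GJ}, the factor at $v$ is, on each Bernstein component, a constant times
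$$(-1)^{\#\{i\,:\,\sigma_i\otimes\chi_v=|\cdot|_E^{\pm1/2}\}}.$$
This proves (a). It also shows that $\sg=\pm1$ everywhere, because each component contains tempered representations.

Finally, the equation $\Eis(f_s)=\Eis(M(s)f_s)$ and \eqref{unram} give
$$L^S(\half+s,\pi\times\chi)=\gamma_S(s,\pi_S)L^S(\half-s,\pi\times\chi),$$
whence (c).
\end{proof}

\begin{prop}\label{even}
The set $\cF^+$ is constructible, is stable under $\hat\Gamma$, and has density $\beta$.
\end{prop}

\begin{proof}
Stability is clear from Lemma \ref{sign}(c). Let $B$ be a closed subset of the Bernstein variety of $H_{S_0}$, and let $\cF_B$ be the set of $\pi$ for which $\pi_{S_0}$ has cuspidal support in $B$. On the representations with $U_{S_0}$-fixed vectors, $B$ is cut out by finitely many central elements $z_i$ of the Hecke algebra. Put $b=\sum z_i^**z_i$, so that $\cA_{\cF_B}$ is the kernel of $\rho(b)$.

In the coordinates $\phi_{il}$, a Hecke operator away from $\fp$ is a matrix of finite sums of left translations by elements of $H(F)\cap K$. So $\rho(b)$ is a matrix over the group ring $\CC[K]$, and $\cF_B$ is closed.

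L\"uck's approximation theorem with complex coefficients \cite{J} states that, for a matrix over a complex group ring, the normalized dimensions of the kernels along a residual chain of finite quotients converge to the von Neumann dimension of the kernel. Here that dimension is the mass at $0$ of the limit of the normalized spectral measures of $\rho(b)$ on $\cA^{K_k}$. For fixed $j$ and large $k$, only the identity contributes to the trace of $\rho(b)^j$, which is $N_k\,b^{*j}(1)$. The limit measure is therefore the image under $b$ of $\dim\sigma^{U_{S_0}}d\sigma$, where $d\sigma$ is Plancherel measure. Thus $d(\cF_B)=\int_B\dim\sigma^{U_{S_0}}d\sigma$.

By Lemma \ref{sign} and inclusion-exclusion, $\cF^+$ is constructible, and
$$d(\cF^+)=\int_{\sg(\sigma)=1}\dim\sigma^{U_{S_0}}d\sigma=\int\|\sigma(e^+)\|_{HS}^2\,d\sigma=\beta.\qedhere$$
\end{proof}

\section{Averaging over twists}

Let $\mathcal G$ be the set of $\pi\in\cF$ such that $L^S(\half,(\pi\otimes\nu)\times\chi)\ne0$ for at least one $\nu\in\hat\Gamma$. It is contained in $\cF^+$. Most of this section is devoted to the following estimate.

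\begin{prop}\label{analytic}
$\liminf_k|\mathcal G|_k/N_k\ge\beta$.
\end{prop}

Let $e_\tau=\dim\tau\cdot\overline{\tr\tau}$. Let $f_k\in I(0)$ be the section equal to $e_\tau$ at infinity, to $1_{K_k}$ at $\fp$, to $1_{U_v}$ at the other finite places of $S$, and to $f_v^\circ$ elsewhere. Let $\kappa_k$ be the kernel of $\sT(f_k)$. The operator $\sT_k=v_k^{-1}\sT(f_k)$ acts on $\cA_\pi^{K_k}$ by $L^S(\half,\pi\times\chi)/b^S(0)$, and it kills the orthogonal complement of $\cA^{K_k}$.

Let $\overline\sT_k$ be the average of $\nu^{-1}\sT_k\nu$ over the characters $\nu$ of $\Gamma/\Gamma_k$. Then
\begin{equation}\label{rankG}
|\mathcal G|_k\ge\rank\overline\sT_k.
\end{equation}
The kernel of $\overline\sT_k$ is $v_k^{-1}\kappa_k(y,x)$ if $\delta(y^{-1}x)\in\Gamma_k$, and is $0$ otherwise. We put $f_k^\sharp=f_k+M(0)f_k$. It is obtained from $f_k$ by replacing $1_{U_{S_0}}$ with $2e^+$.

\subsection{The kernel}

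Write $G_\fp=GL(2n,\QQ_p)$ in blocks adapted to the diagonal and the antidiagonal. Let $t=\mathrm{diag}(p^{-1}1_n,1_n)$, and let $\bar n(b)$ be the lower unipotent matrix with block $b$. Sections of $I(0)$ satisfy $f(tg)=\lambda f(g)$, with $|\lambda|=p^{n^2/2}$. For $h\in K_k$, $k\ge2$,
$$(h,1)=\begin{pmatrix}2h(h+1)^{-1}&(h-1)/2\\0&(h+1)/2\end{pmatrix}\bar n(b),\qquad b=(h+1)^{-1}(h-1),$$
and $h\mapsto b$ maps $K_k$ bijectively onto $\half p^kX_0$. For $k\geq k_0$ the inducing character is trivial on the first factor. Since $t^{-1}\bar n(b)t=\bar n(b/p)$, it follows that
\begin{equation}\label{dilate}
f_k(g)=\lambda^{-j}f_{k_0}(gt^j),\qquad j=k-k_0.
\end{equation}
The same identity holds for $f_k^\sharp$.

Let $\xi=\prod\xi_v$ be the function on $G(\ad)$ given by $\xi(qg)=|\det q|_E^{n/2}$ for $q\in P(\ad)$ and $g$ in a standard maximal compact subgroup. Put $\hgt(g)=\max_{\gamma\in G(F)}\xi(\gamma g)$.

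\begin{lem}\label{thetabound}
\begin{itemize}
\item[(a)] The function $\hgt$ is bounded below by some $c_0>0$, and $\Eis(f_{k_0})\ll\hgt$.
\item[(b)] As $j\to\infty$, $\lambda^{-j}\Eis(f_{k_0})(t^jg)\to f_{k_0}^\sharp(g)$, uniformly for $g$ in compact sets.
\end{itemize}
\end{lem}

\begin{proof}
By (D2) and (D3), $\Eis(f_{k_0})$ is a finite sum of theta integrals over compact quotients $[H']$. The terms $x=0$ add up to $f_{k_0}^\sharp$. An element $a$ of the Levi factor $GL(n)$ of $P$ acts by $\Phi(x)\mapsto\chi(\det a)|\det a|_E^{n/2}\Phi(xa)$.

In a Siegel set $g=ag_0$, where $g_0$ lies in a compact set and $a$ is diagonal with real entries bounded below. So $\xi(g)\gg1$, and the sum over $x$ is $O(\xi(g))$. This gives (a).

The element $t^j$ is a scalar idele of $E$ of norm $p^j$. Modulo $E^\times$ and a compact set it is a large real number, so $\sum_{x\ne0}|\Phi(xt^j)|\to0$, uniformly for $\Phi$ in the bounded families that occur. This gives (b).
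\end{proof}

Put $\xi_k(h)=p^{-jn^2/2}\xi((h,1)t^j)$, and let
$$\mathcal B_k=\{h\in H(\ad):\delta(h)\in\Gamma_k,\ \xi_k(h)\ge c_0p^{-jn^2/2}\}.$$
We have $P(F)\backslash G(F)=H(F)$, and $\xi$ is left invariant under the elements $(y,y)$. So \eqref{dilate} and Lemma \ref{thetabound}(a) have the following consequence: if $\delta(y^{-1}x)\in\Gamma_k$, then
\begin{equation}\label{envelope}
\kappa_k(y,x)\ll\xi_k(h)\quad\text{for some }h\in\mathcal B_k\text{ with }x=yh\text{ in }[H].
\end{equation}

Next let $C\subset H(\ad^\fp)$ be compact and let $l\ge0$. If $h\in C\times K_{k-l}$ and $y$ lies in a compact set, then $t^{-j}(y,y)(h,1)t^j$ stays in a compact set independent of $k$. Indeed $(y,y)$ commutes with $t$, conjugation by $t^{-j}$ contracts the unipotent radical of $P$, and $p^{-j}b$ is bounded. Lemma \ref{thetabound}(b) therefore gives
\begin{equation}\label{pointwise}
\kappa_k(y,yh)=f_k^\sharp(h)+o(1)\qquad(k\to\infty),
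\end{equation}
uniformly for $y\in[H]$ and $h\in C\times K_{k-l}$.

\subsection{The contribution of distant points}

Without the condition on $\delta$, the integral in Lemma \ref{tight} below would be of size $k\,v_k$. The average over twists removes this logarithm, by means of the next lemma.

For an ideal $\fa$ of $E$ prime to $\fp$, let $[\fa]\in\Gamma$ be the class of $a/\bar a$, where $a$ is a finite idele that generates $\fa$ and is trivial at $\fp$.

\begin{lem}\label{ideals}
Uniformly in $R\ge1$, in $k$, and in the coset of $\Gamma_k$,
$$\sum_{N\fa>R,\ [\fa]\in\gamma+\Gamma_k}N\fa^{-1-1/k}\ll kp^{-k}+R^{-1/2d}.$$
\end{lem}

\begin{proof}
By partial summation it suffices to show that at most $O(Bp^{-k}+B^{1-1/2d})$ of these ideals have norm at most $B$. Multiplying by one of finitely many ideals prime to $\fp$, we may assume that $\fa=(\alpha)$, with all conjugates of $\alpha$ of size $O(B^{1/2d})$.

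The class $[\fa]$ is then the image of $\bar\alpha/\alpha\in\ZZ_p^\times$, and the map $\ZZ_p^\times\to\Gamma$ has finite kernel. So $\alpha\equiv u\bar\alpha\pmod{\fw^k}$ for one of $O(1)$ values of $u$. Each such congruence defines a sublattice of $\cO_E$ of index $p^k$. Its $2d$ successive minima are $\gg1$, and their product is $\gg p^k$. A ball of radius $O(B^{1/2d})$ thus contains $O(Bp^{-k}+B^{1-1/2d})$ of its points.
\end{proof}

For $v\notin S$, the function $\xi_v^{2+2s/n}$ is the spherical section at the point $n/2+s$ for the trivial character. Apply \eqref{unram} to the representation $\nu\circ\det$, with $\nu$ unramified and unitary, and put $\nu_E(z)=\nu(z/\bar z)$. For $s\ge0$ we find
\begin{equation}\label{mass}
\int_{H_v}\xi_v(h)^{2+2s/n}\,\nu(\det h)\,dh=\bigl(1+O(q_v^{-2})\bigr)\prod_{i=1}^nL_v(s+i,\nu_E),
\end{equation}
where the first factor does not depend on $\nu$. Let $H_v^0$ be the subgroup of $H_v$ on which the determinant is a unit. Taking $s=0$, and then averaging over $\nu$, we get
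\begin{equation}\label{mass0}
\int_{H_v}\xi_v^2=1+O(q_v^{-1}),\qquad\int_{H_v^0}\xi_v^2=1+O(q_v^{-2}).
\end{equation}

\begin{lem}\label{tight}
For every $\epsilon>0$ there are a compact set $C\subset H(\ad^\fp)$ and an integer $l\ge0$ such that, for all large $k$,
$$\int_{\mathcal B_k\setminus(C\times K_{k-l})}\xi_k(h)^2\,dh\le\epsilon\,v_k.$$
\end{lem}

\begin{proof}
Consider first the factor $\xi_{k,\fp}$ at $\fp$. The norm on $I_\fp(0)$ is invariant under $t$, so $v_k^{-1}\int_{H_\fp}\xi_{k,\fp}^2$ is independent of $k$. Translation by $t^j$ carries $K_{k-l}\subset P_\fp\backslash G_\fp$ to the set of $\bar n(b)$ with $b\in\half p^{k_0-l}X_0$. These sets exhaust the big cell. So the part of the normalized integral outside $K_{k-l}$ tends to $0$ as $l\to\infty$, uniformly in $k\ge l+2$.

Moreover $\xi_{k,\fp}$ is bounded uniformly in $k$, since $\xi(gt^j)\ll p^{jn^2/2}\xi(g)$. At the other places $\xi_v$ is bounded and square integrable on $H_v$, and $\xi_v\le1$ there for $v\notin S$.

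Let $S'$ consist of $S$ and the places with $q_v\le R$. By \eqref{mass0}, the integral of $\xi_k^2$ over $H_{S'}$ is at most $v_k(\log R)^{O(1)}$. On $\mathcal B_k$ we have $\xi^{S'}\gg p^{-kn^2/2}$, and therefore
$$(\xi^{S'})^2\ll(\xi^{S'})^{2+2s/n},\qquad s=1/k.$$
By \eqref{mass}, the image in $\Gamma/\Gamma_k$ of the measure $(\xi^{S'})^{2+2s/n}dh$ on $H(\ad^{S'})$ is $1+O(R^{-1})$ times the measure that puts the mass $\prod_iN\fa_i^{-s-i}$ at $[\fa_1\cdots\fa_n]$, for each $n$-tuple of ideals prime to $S'$.

Remove from the first measure the mass $1$ carried by $U^{S'}$, and from the second the trivial $n$-tuple. Every non-trivial ideal prime to $S'$ has norm greater than $R$. We apply Lemma \ref{ideals} to $\fa_1$ and sum trivially over the other $\fa_i$. This shows that what remains gives mass $O(kp^{-k}+R^{-1/2d})$ to each point of $\Gamma/\Gamma_k$. So the $h\in\mathcal B_k$ with $h^{S'}\notin U^{S'}$ contribute at most
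$$v_k(\log R)^{O(1)}\bigl(kp^{-k}+R^{-1/2d}\bigr).$$
Choose $R$ so that this is less than $\epsilon v_k/2$ for large $k$. Then take $C=C'\times U^{S'}$, with $C'\subset H_{S'\setminus\fp}$ compact. If $C'$ and $l$ are large enough, the remaining $h$ contribute less than $\epsilon v_k/2$.
\end{proof}

\subsection{Proof of Proposition \ref{analytic}}

We may assume that $\beta>0$. Let $H^0=H(\ad^\fp)\cap\prod_vH_v^0$. This is the kernel of $\delta$ on $H(\ad^\fp)$. Indeed, if $\delta(h)=0$, then some power of $\det h$ is the product of a global element and of units away from $\fp$. The global element has trivial $\fp$-component, so it is $1$.

Let $a$ be the product of $1_{H^0}$ and the component of $f_k^\sharp$ away from $\fp$. Thus
$$a=2e_\tau\otimes e^+\otimes\bigotimes_{v\in S\text{ split},\,v\ne\fp}1_{U_v}\otimes\bigotimes_{v\notin S}a_v,\qquad a_v=f_v^\circ1_{H_v^0}.$$
By \eqref{mass0}, $\|a_v\|^2=1+O(q_v^{-2})$, so $a$ is square integrable.

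Let $C$ and $l$ be as in Lemma \ref{tight}. Enlarging $C$, we may assume that it is bi-invariant under $H_\infty U$ and that $\|a-a1_C\|^2<\epsilon$. For large $k$ the map $h\mapsto yh\in[H]$ is injective on $C\times K_{k-l}$, for every $y$. Also $\delta(C)$ is finite, so for large $k$ an element $h\in C\times K_k$ has $\delta(h)\in\Gamma_k$ only if $h^\fp\in H^0$.

We compare the kernel of $\overline\sT_k$ with that of $\rho_k(a1_C)=v_k^{-1}\rho(a1_C\otimes1_{K_k})$. For $x\in y(C\times K_{k-l})$ we use \eqref{pointwise}. For the other $x$ we use \eqref{envelope} and Lemma \ref{tight}. The result is
\begin{equation}\label{HS}
\limsup_{k\to\infty}\ v_k\,\bigl\|\overline\sT_k-\rho_k(a1_C)\bigr\|_{HS}^2\ll\epsilon.
\end{equation}

Let $b=\bigotimes b_v$ lie in the spherical Hecke algebra outside $S$, and put $\mathsf B_k=\rho(b)\overline\sT_k$. For a fixed compactly supported function and large $k$, only the identity contributes to the trace of $\rho_k$. Letting $\epsilon\to0$ in \eqref{HS}, we conclude that
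$$v_k\tr\mathsf B_k\to\vol[H]\,(b*a)(1),\qquad v_k\|\mathsf B_k\|_{HS}^2\to\vol[H]\,\|b*a\|^2.$$
Now $\rank\overline\sT_k\ge\rank\mathsf B_k\ge|\tr\mathsf B_k|^2/\|\mathsf B_k\|_{HS}^2$. Since $e_\tau(1)=\|e_\tau\|^2=(\dim\tau)^2$ and $e^+(1)=\|e^+\|^2=\beta$, this gives
$$\liminf_{k\to\infty}\frac{\rank\overline\sT_k}{N_k}\ge\beta\prod_{v\notin S}\frac{|(b_v*a_v)(1)|^2}{\|b_v*a_v\|^2}.$$

For $q_v>R$ take $b_v=1_{U_v}$. These factors have product $1+O(R^{-1})$. For each of the finitely many other $v$, the Satake transform of $a_v$ is continuous and nowhere zero on the tempered spectrum. At an inert place it is $L_v(\half,\pi\times\chi)/b_v(0)$, with the denominator of \eqref{unram}. At a split place it is the average of this positive quantity over the unitary unramified twists of $\pi_v$. By the Stone-Weierstrass and Plancherel theorems, we can choose the function $b_v$ so that $b_v*a_v$ is arbitrarily close to $1_{U_v}$ in $L^2$. The product can thus be made arbitrarily close to $1$, and \eqref{rankG} completes the proof. \qed

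\subsection{The main theorem}

\begin{thm}\label{mainthm}
Assume Hypothesis \ref{onesign}. Then $|\cF^+|_k=\beta N_k+O(p^{-k}N_k)$, and
$$\bigl|\{\pi\in\cF^+:L^S(\half,\pi\times\chi)=0\}\bigr|_k=o(N_k).$$
If we count only those $\pi$ that are tempered at the places in $S_0$, the right-hand side can be replaced by $O(p^{-k}N_k)=O(N_k^{1-1/n^2})$.
\end{thm}

\begin{proof}
The first assertion is Proposition \ref{even}. Together with Proposition \ref{analytic}, it shows that $|\cF^+\setminus\mathcal G|_k=o(N_k)$.

The set $Z$ is closed by Corollary \ref{closed}, so $Z\setminus Z_\infty$ is negligible by Corollary \ref{twist}. By Lemma \ref{ZL}, $Z_\infty$ does not meet $\mathcal G$. Hence $|Z\cap\cF^+|_k=o(N_k)$. This set is constructible, so Corollary \ref{density} shows that
\begin{equation}\label{key}
Z\cap\cF^+\ \text{is negligible.}
\end{equation}
Now suppose $\pi\in\cF^+$ has vanishing central value. By Lemma \ref{ZL}, it lies in $Z$ if it is tempered at $S_0$, and it lies in $Z$ or in $\cF^+\setminus\mathcal G$ in any case.
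\end{proof}

\begin{rmk}
If $\pi$ is tempered everywhere, its local $L$-factors are regular at $\half$. The order of vanishing is then that of the complete $L$-function, and $\pi\in\cF^+$ means that the root number is $+1$.
\end{rmk}

\begin{rmk}
The set $\cF$ may be replaced by the set of forms with $\chi$ fixed and $n=1$. The theorem then says that the number of exceptions is bounded independently of $k$, which is a result of the type proved in \cite{Ro}.
\end{rmk}

\section{Large weights and Gross-Prasad periods}

\subsection{Large weights}

We now fix the level $UK$ and let the weight at $v_0$ vary. Fix an irreducible representation $\tau'$ of $\prod_{v\mid\infty,\,v\neq v_0}H_v$, and fix a sign. Let $\cF(D)$ be the set of automorphic $\pi$ with $\pi^{UK}\ne0$ that have type $\tau'$ at the real places other than $v_0$, and whose exponents at $v_0$ all have the given sign and satisfy
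$$\sum_i|a_i+m/2|\le D+n^2/2.$$
We count $\pi$ with the weight $m(\pi)\dim\pi_\infty\dim\pi_f^{UK}$. The total is $N(D)\asymp D^{n^2}$.

\begin{thm}\label{weightthm}
The $\pi\in\cF(D)$ for which $L^S(s,\pi\times\chi)$ has even order at $\half$ have total weight $\beta N(D)+O(D^{n^2-1})$. Those among them that are tempered at $S_0$ and have $L^S(\half,\pi\times\chi)=0$ have total weight $O(D^{n^2-1})$.
\end{thm}

Any level contains one of the form $UK$, so the bound on tempered exceptions holds at every fixed level. For the proof we need the moments of the measures of \S3. Our choice of isomorphism in \S1 identifies the complexification of $H_{v_0}$ with the base change of $H_\fp=GL(n)$.

\begin{lem}\label{moments}
There is a $GL(n)$-equivariant isomorphism of $\Sym(\WW_{v_0})$ with the ring of polynomials on $X$ with the following property. If $\varphi^\fp$ is the vacuum at $v_0$ and a Fock vector at the other real places, then $\mu[Q\varphi^\fp]=Q\cdot\mu[\varphi^\fp]$ for all $Q\in\Sym(\WW_{v_0})$.
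\end{lem}

\begin{proof}
We keep the notation of the proof of Proposition \ref{bounded}. The formal group of $A$ over $\cO$ is a product $\hat A_1\times\hat A_2$, where $\hat A_1$ is the formal torus attached to $A[\bar\fw^\infty]$. Its tangent space is $\WW_{v_0}$. The \'etale isogenies $A'\to A$ identify all the formal groups, and $\hat A_1$ is the union of the $\cY_k$.

The actions of the $\cY_k$ are compatible as $k$ varies. They define an isomorphism of $\cL|_{\hat A_1\times\hat A_2}$ with the pullback of $\cL|_{\hat A_2}$. Each $x\in X_0$ defines a character $e_x$ of $\hat A_1$, namely the one by which $Y$ acts at the point $x$. Under the isomorphism, the section attached to $\varphi_f^\fp\otimes\varphi_\fp$, for $\varphi_\fp\in C^\infty(X_0)$, becomes $\int\varphi_\fp(x)e_x\,d\boldsymbol\mu(x)$. Here $\boldsymbol\mu(B)$ is the restriction of $s(\varphi_f^\fp\otimes1_B)$ to $\hat A_2$. Indeed, the two sides agree on every $\cY_k\times\hat A_2$.

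Pass to the generic fibre, and expand in the linear coordinates $z=(z_1,z_2)$ of $\WW_\infty$. Then $e_x=\exp(x,z_1)$, for a pairing that identifies $\WW_{v_0}$ with the space of linear forms on $X$. We obtain an identity of formal power series
$$\vartheta(\varphi_f^\fp\otimes\varphi_\fp;z_1,z_2)=u(z_1,z_2)\int\varphi_\fp(x)\exp(x,z_1)\,d\boldsymbol\mu(x;z_2).$$
The series $u$ compares the isomorphism above with the one given by the complex uniformization, and $u(0,z_2)=1$.

Both isomorphisms, and the pairing, are compatible with passing to sublattices. So $u$ and the pairing depend on neither $\fL$ nor $\varphi_f^\fp$. By transport of structure they are invariant under $H(F)$. The center $U(1)(F)$ is Zariski dense in $\prod_{v\mid\infty}U(1)$, so $u$ is invariant under scaling $z_1$. Hence $u=1$, and the lemma follows by comparing coefficients with \eqref{reduced}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{weightthm}]
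Let $\omega_0$ be the character of $H_{v_0}$ on the vacuum. Use the notation of the previous sections for $\tau=\omega_0^{-1}\otimes\tau'$. All the weights in $\cF(D)$ have the same $V_\infty$ as this $\tau$.

As functions of $h\in H_{v_0}$, the forms that belong to $\cF(D)$ are the products of $\omega_0(h)^{-1}$ with elements of $\Pol_D$. So the space of these forms is identified with $\Pol_D^r$, with the same $r$ as before. A Hecke operator at $S_0$ acts through left translations by elements of $H(F)\cap K$, and it is given by the same matrix over $\CC[K]$ as in \S4.

Define the vanishing set in $\cF(D)$ as in \S2, and apply the proof of Proposition \ref{thetaker} with $k=k_0$. Write the test vectors as $Q'\varphi^\fp$, with $\varphi^\fp$ the vacuum at $v_0$, and let $(\mu_{il})$ be the row attached to $\varphi^\fp$. By Lemma \ref{moments}, the form $(Q_{il})\in\Pol_D^r$ belongs to the vanishing set if and only if
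$$\sum_{i,l}\int_K\Bigl(\int_{H_{v_0}}Q_{il}(h)Q'(h^{-1}x)\,dh\Bigr)d\mu_{il}(x)=0$$
for all $Q'$ and all rows. As $Q'$ varies, the inner integrals run through the linear span of the right translations of $\Pol_D$ by elements of $K$, since $K$ is Zariski dense. The condition is therefore that $(Q_{il})$ lie in $\cM^\perp$, for the same $\cM$ that defines $Z$.

By Lemma \ref{sign}, the even set and its intersection with the vanishing set are thus the same Boolean combinations of kernels as $\cF^+$ and $Z\cap\cF^+$. The two formulas of Proposition \ref{corank} involve the same integers. So these sets have densities $\beta$ and $0$, by Proposition \ref{even} and \eqref{key}, with error $O(D^{n^2-1})$. We conclude by Lemma \ref{ZL}.
\end{proof}

\subsection{Twists and periods}

We return to the family $\cF$. The first corollary extends the theorems of Rohrlich and Vatsal to almost all representations of $H$.

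\begin{cor}
Assume Hypothesis \ref{onesign}. For all $\pi\in\cF^+$ that are tempered at $S_0$ and lie outside a negligible set, we have $L^S(\half,(\pi\otimes\nu)\times\chi)\ne0$ for all but finitely many $\nu\in\hat\Gamma$.
\end{cor}

\begin{proof}
By \eqref{key} we may assume $\pi\notin Z$. Then $(\mu\phi)(1)\ne0$ for some $\phi\in\cA_\pi$ and some row $\mu$ of Proposition \ref{thetaker}. The function $\nu\mapsto(\mu(\nu\phi))(1)$ is the Fourier transform of a non-zero measure on $\Gamma\cong\ZZ_p$. It has finitely many zeros, by Weierstrass preparation. For all other $\nu$ we have $\pi\otimes\nu\notin Z$, and Lemma \ref{ZL} applies.
\end{proof}

Finally, let $\chi_0,\dots,\chi_n$ be distinct unitary Hecke characters of $E$ that restrict to $\eta^n$, each satisfying Hypothesis \ref{onesign}. The isobaric sum $\Xi=\chi_0\boxplus\dots\boxplus\chi_n$ is the parameter of an endoscopic packet on unitary groups in $n+1$ variables. Let $\cF'\subset\cF$ be the set of everywhere tempered $\pi$ such that
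\begin{itemize}
\item $\pi$ has a weak base change $\Pi$ to $GL(n)_E$ that is a hermitian Arthur parameter in the sense of \cite{BCZ};
\item all the $\Pi\otimes\chi_i$ have root number $+1$.
\end{itemize}

\begin{cor}\label{GP}
For all $\pi\in\cF'$ outside a negligible set, $L(\half,\Xi\times\Pi)\neq0$. For these $\pi$ there are hermitian spaces $W'\subset W''$ of dimensions $n$ and $n+1$, and a cuspidal representation of $U(W'')\times U(W')$ with weak base change $\Xi\otimes\Pi$, whose period over $U(W')$ is not zero.
\end{cor}

\begin{proof}
We have $L(s,\Xi\times\Pi)=\prod_iL(s,\Pi\otimes\chi_i)$, and the local factors are regular and non-zero at $\half$. Apply Theorem \ref{mainthm} to each $\chi_i$, noting that a finite union of negligible sets is negligible. The second assertion is equivalent to the first, by the main theorem of \cite{BCZ}.
\end{proof}

Thus, for these endoscopic parameters, the non-zero period whose existence is the starting point of \cite{H14} is found for almost every parameter on the smaller group that has the right signs. We do not know how to treat a cuspidal parameter in place of $\Xi$, or how to remove Hypothesis \ref{onesign}.

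\begin{thebibliography}{DDMS}

\bibitem[BF]{BF} O. Balkanova and D. Frolenkov, Non-vanishing of automorphic $L$-functions of prime power level, arXiv:1605.02434.

\bibitem[BK]{BK} K. Bannai and S. Kobayashi, Algebraic theta functions and the $p$-adic interpolation of Eisenstein-Kronecker numbers, {\it Duke Math. J.}, {\bf 153} (2010), 229--295.

\bibitem[BCZ]{BCZ} R. Beuzart-Plessis, P.-H. Chaudouard, and M. Zydor, The global Gan-Gross-Prasad conjecture for unitary groups: the endoscopic case, {\it Publ. Math. IH\'ES}, {\bf 135} (2022), 183--336.

\bibitem[Br]{Br} A. Brumer, The rank of $J_0(N)$, {\it Ast\'erisque}, {\bf 228} (1995), 41--68.

\bibitem[CE]{CE} F. Calegari and M. Emerton, Bounds for multiplicities of unitary representations of cohomological type in spaces of cusp forms, {\it Ann. of Math.}, {\bf 170} (2009), 1437--1446.

\bibitem[DDMS]{DDMS} J. Dixon, M. du Sautoy, A. Mann, and D. Segal, {\it Analytic pro-$p$ groups}, 2nd ed., Cambridge University Press (1999).

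\bibitem[EHLS]{EHLS} E. Eischen, M. Harris, J.-S. Li, and C. Skinner, $p$-adic $L$-functions for unitary groups, {\it Forum Math. Pi}, {\bf 8} (2020), e9.

\bibitem[EW]{EW} E. Eischen and X. Wan, $p$-adic Eisenstein series and $L$-functions of certain cusp forms on definite unitary groups, arXiv:1404.7153.

\bibitem[Fi]{Fi} T. Finis, Divisibility of anticyclotomic $L$-functions and theta functions with complex multiplication, {\it Ann. of Math.}, {\bf 163} (2006), 767--807.

\bibitem[Fu]{Fu} W. Fu, Sharp bounds for multiplicities of Bianchi modular forms, arXiv:2201.11190.

\bibitem[GI]{GI} W. T. Gan and A. Ichino, Formal degrees and local theta correspondence, {\it Invent. Math.}, {\bf 195} (2014), 509--672.

\bibitem[GQT]{GQT} W. T. Gan, Y. Qiu, and S. Takeda, The regularized Siegel-Weil formula (the second term identity) and the Rallis inner product formula, {\it Invent. Math.}, {\bf 198} (2014), 739--831.

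\bibitem[H79]{H79} M. Harris, $p$-adic representations arising from descent on abelian varieties, {\it Compositio Math.}, {\bf 39} (1979), 177--245; correction, {\bf 121} (2000), 105--108.

\bibitem[H14]{H14} M. Harris, Testing rationality of coherent cohomology of Shimura varieties, {\it Contemp. Math.}, {\bf 614} (2014), 81--95.

\bibitem[HKS]{HKS} M. Harris, S. Kudla, and W. J. Sweet, Theta dichotomy for unitary groups, {\it J. Amer. Math. Soc.}, {\bf 9} (1996), 941--1004.

\bibitem[I]{I} A. Ichino, A regularized Siegel-Weil formula for unitary groups, {\it Math. Z.}, {\bf 247} (2004), 241--277.

\bibitem[IS]{IS} H. Iwaniec and P. Sarnak, The non-vanishing of central values of automorphic $L$-functions and Landau-Siegel zeros, {\it Israel J. Math.}, {\bf 120} (2000), 155--177.

\bibitem[J]{J} A. Jaikin-Zapirain, The base change in the Atiyah and the L\"uck approximation conjectures, {\it Geom. Funct. Anal.}, {\bf 29} (2019), 464--538.

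\bibitem[KS]{KS} N. Katz and P. Sarnak, Zeroes of zeta functions and symmetry, {\it Bull. Amer. Math. Soc.}, {\bf 36} (1999), 1--26.

\bibitem[LR]{LR} E. Lapid and S. Rallis, On the local factors of representations of classical groups, in {\it Automorphic representations, $L$-functions and applications: progress and prospects}, de Gruyter (2005), 309--359.

\bibitem[Li]{Li} J.-S. Li, Non-vanishing theorems for the cohomology of certain arithmetic quotients, {\it J. Reine Angew. Math.}, {\bf 428} (1992), 177--217.

\bibitem[Lo]{Lo} D. Loeffler, $P$-adic $L$-functions in universal deformation families, arXiv:2003.13738.

\bibitem[MRY]{MRY} P. Michel, D. Ramakrishnan, and L. Yang, Bessel periods on $U(2,1)\times U(1,1)$, relative trace formula and non-vanishing of central $L$-values, arXiv:2309.08490.

\bibitem[Mu]{Mu} D. Mumford, with M. Nori and P. Norman, {\it Tata lectures on theta III}, Birkh\"auser (1991).

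\bibitem[Ro]{Ro} D. Rohrlich, On $L$-functions of elliptic curves and anticyclotomic towers, {\it Invent. Math.}, {\bf 75} (1984), 383--408.

\bibitem[V]{V} V. Vatsal, Uniform distribution of Heegner points, {\it Invent. Math.}, {\bf 148} (2002), 1--46.

\bibitem[WW]{WW} H. Wang and S. Wang, Non-vanishing of central $\mathrm{GL}_3$ $L$-values in the level aspect, arXiv:2611.17891.

\bibitem[X]{X} H. Xue, Proportion of Hecke eigenforms with nonzero central $L$-values, I and II, arXiv:2612.44066 and arXiv:2612.44072.

\bibitem[Z]{Z} W. Zhang, Fourier transform and the global Gan-Gross-Prasad conjecture for unitary groups, {\it Ann. of Math.}, {\bf 180} (2014), 971--1049.

\end{thebibliography}
\end{document}
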